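\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\newtheorem{problem}[theo]{Problem}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\SSS}{{\mathbb{S}}}
\newcommand{\calL}{{\mathcal{L}}}
\newcommand{\calO}{{\mathcal{O}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Metric Homotopy Recognizes Lipschitz Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lipschitz analogue of the Poincar\'e conjecture for subanalytic germs of every dimension. A closed subanalytic germ is bi-Lipschitz homeomorphic to $\RR^n$ if and only if its weak tangents are contractible and their conical factors have homotopy spheres of the expected dimensions as links. This extends the theorem of Siebenmann and Sullivan on polyhedra. It follows that linearly locally contractible subanalytic manifolds of dimension at most four are Lipschitz manifolds, and that bi-H\"older charts of all exponents less than one can be replaced by a bi-Lipschitz chart. We also characterize the germs that are metric cones over Lipschitz manifolds. Finally we answer two questions of Fern\'andez de Bobadilla, Heinze and Pe Pereira: the moderately discontinuous fundamental groups of a normal surface singularity determine neither its inner geometry nor whether it is Lipschitz normally embedded.
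\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We give a homotopy theoretic criterion, necessary and sufficient in every dimension, for a subanalytic germ to be bi-Lipschitz homeomorphic to Euclidean space. Moderately Discontinuous (MD) Homology and Homotopy were built in \cite{MDH} and \cite{MDpi} as an algebraic topology for the Lipschitz geometry of germs. Such invariants show that two germs are different. We are concerned with the opposite task, which is to produce a bi-Lipschitz homeomorphism from homotopical information.

The information we use is carried by the weak tangents of a germ $(X,0)$, that is, the limits of $(X-x_k)/r_k$ with $x_k\to0$ in $X$ and $r_k\to0$. In the language of \cite{MDpi}, a typical one is the space of $b$-points lying within distance $O(t^b)$ of a given arc. Our main result (Theorem~\ref{theo:main}) says that \emph{$(X,0)$ is bi-Lipschitz homeomorphic to $(\RR^n,0)$ if and only if all its weak tangents are contractible and, whenever one of them is the product of $\RR^j$ and a cone $C$, the set $C\setminus\{0\}$ has the homotopy type of $\SSS^{n-j-1}$}. The singularities of $X$ are arbitrary. The homeomorphism is not claimed to be subanalytic (see Remark~\ref{rem:PL}).

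For polyhedra this is due to Siebenmann and Sullivan \cite{SS}. There each weak tangent is a translate of a tangent cone, whereas a subanalytic set can hide topology at every rate $t^b$. For surfaces with the inner metric the criterion follows from Birbrair's classification \cite{Bi}. For complex analytic sets with the outer metric, Lipschitz regularity is the same as smoothness \cite{BFLS,Sa1}, and has been characterized by metric topology in \cite{MDH,FS}. These results rest on the multiplicity and do not apply to real sets or to the inner metric. For general metric spaces, sufficient conditions for bi-Lipschitz charts are known in terms of flatness or Sobolev regularity \cite{DT,HK}. Our sets need not be close to planes.

The theorem has several consequences. A subanalytic topological manifold of dimension at most four is a Lipschitz manifold as soon as it is linearly locally contractible (Corollary~\ref{cor:four}). This fails in dimension five \cite{SS}, and outside the subanalytic category it fails already in dimensions two and three, even for Ahlfors regular spaces \cite{La,Se}. A subanalytic germ with bi-H\"older charts of every exponent less than one has a bi-Lipschitz chart (Corollary~\ref{cor:holder}); the complex outer case is due to Sampaio \cite{Sa2}. We also characterize the germs that are bi-Lipschitz to cones over Lipschitz manifolds (Theorem~\ref{theo:conical}). Metric conicalness was characterized for normal complex surfaces in \cite{BNP}, and obstructions in higher dimension were found in \cite{BFG,BFGO}.

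The main difficulty is a circularity of constants. Sullivan's theory \cite{Su,TV} glues bi-Lipschitz charts that are close to each other, but the required closeness depends on their constants, and these grow from one scale to the next. We separate the two issues. Controlled topology gives a gluing theorem whose threshold of closeness does not depend on the Lipschitz constants (Proposition~\ref{prop:glue}). O-minimality bounds the total variation of $(X-x)/r$ as a function of $r$. In a counterexample of least variation, each departure from the limit cone spends a definite amount of variation, so uniform charts exist below it. These charts can then be glued.

In the last section we show that the MD groups themselves, without localization along arcs, are too coarse for the two recognition questions singled out in \cite{MDpi}. Both have negative answers (Theorems~\ref{theo:LNE} and~\ref{theo:inner}). We close with two open problems.

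\section{Setting and notation}

Subanalytic means globally subanalytic. All sets are closed in $\RR^N$ unless said otherwise, and carry the outer metric. Results for the inner metric follow by passing to a normal embedding \cite{BM}. Maps are not assumed to be subanalytic, and manifolds have no boundary. We write $B(x,r)$ for open balls and $B_r=B(0,r)$. A cone is a nonempty closed set invariant under positive dilations. We put $\SSS^{-1}=\emptyset$.

Two sets are \emph{$\epsilon$-close in $O$} if every point of either one that lies in $O$ is within distance $\epsilon$ of the other. We write $M_i\to M$ if the distance functions converge locally uniformly. The closed sets containing $0$ form a compact space for this convergence, with metric
\begin{equation}\label{eq:D}
D(M,M')=\int_{\RR^N}|\dist(z,M)-\dist(z,M')|\,e^{-|z|}\,dz .
\end{equation}

\subsection{Weak tangents}

\begin{definition}[Weak tangent]
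A \emph{tame sequence} is a sequence $(X_i)$ of closed fibres of one subanalytic family. A \emph{weak tangent} of $(X_i)$ is a limit of sets $(X_{i_k}-x_k)/r_k$, where $i_k\to\infty$, $r_k\to0$, and the points $x_k\in X_{i_k}$ stay in a compact subset of $B_1$.

The weak tangents of a subanalytic germ $(X,0)$ are those of the sequence of dilates $(iX)$. Equivalently, they are the limits of $(X-x_k)/r_k$ with $x_k\to0$ in $X$ and $r_k\to0$. Those obtained with $r_k=o(|x_k|)$ are said to be \emph{off the vertex}.
\end{definition}

Hausdorff limits of fibres of a subanalytic family are subanalytic \cite{LS}. So weak tangents are triangulable and are neighbourhood retracts. By a diagonal argument, a limit of rescalings of a weak tangent about its points is again a weak tangent.

\begin{definition}\label{def:HE}
A tame sequence, or a germ, is \emph{homotopically $n$-Euclidean} if
\begin{enumerate}[(i)]
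\item every weak tangent is contractible, and
\item whenever a weak tangent is an orthogonal product $\RR^j\times C$ with $j\geq0$ and $C$ a cone, we have $j\leq n$ and $C\setminus\{0\}\simeq\SSS^{n-j-1}$.
\end{enumerate}
\end{definition}

\begin{remark}
Let $\mathfrak p$ be a point of $X$ in the sense of \cite{MDpi}, that is, a linearly vertex approaching arc, and let $b>1$ be rational. The points of the weak tangent $\lim_{t\to0}(X-\mathfrak p(t))/t^b$ correspond to the $b$-points $\mathfrak q$ with $|\mathfrak q(t)-\mathfrak p(t)|=O(t^b)$. Thus (i) asks for the vanishing of $b$-MD homotopy localized at $\mathfrak p$. The homotopy groups of $C\setminus\{0\}$ in (ii) are the groups $MD\pi^1_*(C)$.
\end{remark}

\begin{example}
All tangent cones of the real surface $z^3=x^6z+x^7y$ are planes. Rescaling by $t^3$ about $(t,0,0)$ gives three parallel planes in the limit. So tangent cones at fixed points cannot replace weak tangents in what follows.
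\end{example}

\subsection{Charts and linear contractibility}

\begin{definition}
Let $x\in M$, $r>0$ and $L,\lambda\geq1$.

The set $M$ is \emph{$L$-Euclidean at $(x,r)$} if there is an $L$-bi-Lipschitz embedding into $M$ of the closed ball of radius $r/L$ in $\RR^n$ which sends $0$ to $x$ and whose image contains $M\cap B(x,r/L^2)$.

The set $M$ is \emph{$\lambda$-LLC at $(x,r)$} if, for all $s\leq r$ and $k<N$, every map $\SSS^k\to M\cap B(x,s)$ is null-homotopic in $M\cap B(x,\lambda s)$. A germ is \emph{linearly locally contractible} (LLC) if this holds with fixed $\lambda,r$ at all points near the vertex.
\end{definition}

Being $L$-Euclidean is preserved when $L$ increases or $r$ decreases, and it implies being $L^2$-LLC at $(x,r/L^2)$. If $M$ is $L$-Euclidean at $(x,sr)$ with $s\leq1$, then it is $(L/s)$-Euclidean at $(x,r)$.

\begin{theo}[Recognition theorem]\label{theo:main}
For a closed subanalytic germ $(X,0)$ and $n\geq1$ the following are equivalent.
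\begin{enumerate}[(1)]
\item $(X,0)$ is bi-Lipschitz homeomorphic to $(\RR^n,0)$.
\item Every weak tangent of $(X,0)$ is bi-Lipschitz homeomorphic to $\RR^n$.
\item $(X,0)$ is homotopically $n$-Euclidean.
\item $(X,0)$ is a germ of LLC topological $n$-manifold, and $C\setminus\{0\}$ is simply connected for every weak tangent $\RR^j\times C$ with $C$ a cone of dimension at least $4$.
\end{enumerate}
\end{theo}

The substance is $(3)\Rightarrow(1)$, which is proved in Section~\ref{sec:recog}. The other implications are proved in Section~\ref{sec:easy}.

\section{Weak tangents and their basic properties}

The arguments of this section are in the tradition of regular convergence \cite{Be,GPW}.

\subsection{Contractibility}

\begin{lema}\label{lem:retr}
Given $\lambda$ there is $\Lambda=\Lambda(\lambda,N)$ with the following property. For a closed set $M$, consider the points $z$ such that, with $d=\dist(z,M)$, the set $M$ is $\lambda$-LLC at $(x,\Lambda d)$ for all $x\in M\cap B(z,\Lambda d)$. On the set of these points there is a continuous map $\pi$ to $M$ with $|\pi(z)-z|\leq\Lambda\dist(z,M)$.
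\end{lema}

\begin{proof}
Triangulate $\RR^N\setminus M$ by simplices whose diameter is at most their distance to $M$. Send each vertex to a nearest point of $M$, and extend over the simplices that contain a point $z$ as above, one skeleton at a time. Each step multiplies the bound on the displacement by a constant depending on $\lambda$. Put $\pi=\mathrm{id}$ on $M$.
\end{proof}

\begin{prop}\label{prop:LLC}
All weak tangents of a tame sequence $(X_i)$ are contractible if and only if for each $a<1$ there are $\lambda,r_0$ such that, for large $i$, the set $X_i$ is $\lambda$-LLC at $(x,r_0)$ for all $x\in X_i\cap B_a$. In that case each weak tangent is LLC with one constant at all points and all scales.
\end{prop}

\begin{proof}
Assume the LLC condition and let $Y$ be a weak tangent. Push a sphere in $Y\cap B(y,s)$ to an approximating set by Lemma~\ref{lem:retr}, fill it there, and bring the disc back with a fixed neighbourhood retraction onto $Y$. The displacements tend to zero, so the sphere is null-homotopic in $Y\cap B(y,3\lambda s)$. By Lemma~\ref{lem:retr}, $Y$ is a retract of $\RR^N$, hence contractible.

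Conversely, assume that the weak tangents are contractible. We claim that for $a<1$ and $\epsilon>0$ there are $R,r_0$ such that, for large $i$, $x\in X_i\cap B_a$ and $r\leq r_0$,
\begin{itemize}
\item[$(*)$] $X_i\cap B(x,r)$ contracts inside $\{z\in B(x,Rr):\dist(z,X_i)<\epsilon r\}$.
\end{itemize}
Otherwise there are counterexamples with $i,R\to\infty$ and $r\to0$ whose rescalings converge to a weak tangent $Y$. Move their unit balls into a fixed compact part of $Y$ along short segments, and contract that part in $Y$. This gives a contradiction.

Suppose by induction that spheres of dimension less than $k$ can be filled with linear control, for every $a<1$. Fill a $k$-sphere in $X_i\cap B(x,r)$ by $(*)$ and triangulate the disc finely. By induction we can move the $k$-skeleton into $X_i$, fixing the boundary, with displacement $O(\epsilon r)$. Choose $\epsilon$ so that the boundary of each $(k+1)$-simplex then has diameter less than $r/2$. Fill these boundaries by $(*)$ and repeat. The resulting maps of the disc change by $O(2^{-m}Rr)$ at step $m$. They converge to a filling in $X_i$ of diameter $O(Rr)$.
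\end{proof}

\subsection{Links}

\begin{lema}\label{lem:link}
If $(Y,0)$ is an LLC subanalytic germ with tangent cone $T$, then the link of $Y$ is homotopy equivalent to $T\setminus\{0\}$.
\end{lema}

\begin{proof}
Let $A_m=\{1/m\leq|z|\leq m\}$ and $Y_t=Y/t$. For small $t$, Lemma~\ref{lem:retr} gives maps
$$T\cap A_2\to Y_t\cap A_3\to T\cap A_4\to Y_t\cap A_5$$
with small displacement. Retracting segments shows that the composite of two consecutive maps is homotopic to the inclusion. The inclusions are homotopy equivalences by the conical structure theorem. Hence so is the middle map.
\end{proof}

\begin{lema}\label{lem:hm}
Suppose that a tame sequence is homotopically $n$-Euclidean, or that it is the sequence $(iX)$ for a germ of LLC topological $n$-manifold. Then its weak tangents are homology $n$-manifolds.
\end{lema}

\begin{proof}
Let $Y$ be a weak tangent. In the first case its tangent cones are weak tangents, so its links are homotopy equivalent to $\SSS^{n-1}$ by Proposition~\ref{prop:LLC} and Lemma~\ref{lem:link}.

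The second case is Begle's argument. Let $M_k\to Y$ be the rescalings, fix $y\in Y$, and put
$$A(r)=H_*(Y,Y\setminus\bar B(y,r)),\qquad A_k(r)=H_*(M_k,M_k\setminus\bar B(y,r)).$$
The system $A(r)$ is constant for small $r$. For large $k$, the retractions interleave it with the system $A_k(r)$ at any fixed finite set of radii. Bounded parts of $M_k$ are null-homotopic in $M_k$ by Lemma~\ref{lem:retr}, hence orientable. Duality identifies $A_k(r)$ with $\check H^{n-*}(M_k\cap\bar B(y,r))$. So, when $r'/r$ is smaller than a fixed constant, the image of $A_k(r)\to A_k(r')$ is one copy of $\ZZ$, in degree $n$. By the interleaving, $A(r)$ is a nonzero subgroup of this image.
\end{proof}

Recall that polyhedral homology manifolds of dimension at most three are manifolds. In dimension at least four, such a polyhedron is a topological manifold if the links of its points are simply connected. This follows from Perelman's theorem in dimension four, and is the theorem of Edwards and Cannon \cite{Ed,Ca} in higher dimension.

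\begin{lema}\label{lem:Psi}
Let $Y=\RR^j\times C$, with $C$ a cone, be a weak tangent of a homotopically $n$-Euclidean sequence. Then $\Sigma=\{z\in C:|z|=1\}$ is homeomorphic to $\SSS^{n-j-1}$.
\end{lema}

\begin{proof}
Near $(0,\sigma)$, with $\sigma\in\Sigma$, the set $Y$ is bi-Lipschitz to $\RR^{j+1}\times\Sigma$. So $\Sigma$ is LLC. The tangent cone of $Y$ at that point is the weak tangent $\RR^{j+1}\times T_\sigma\Sigma$. By Lemma~\ref{lem:link} the link of $\Sigma$ at $\sigma$ is homotopy equivalent to $\SSS^{n-j-2}$. Hence $\Sigma$ is a closed topological manifold of dimension $n-j-1$. It is a homotopy sphere, and the topological Poincar\'e conjecture holds in all dimensions (Newman, Freedman, Perelman).
\end{proof}

A homeomorphism $\theta:\SSS^{n-j-1}\to\Sigma$ gives a homeomorphism
\begin{equation}\label{eq:Psi}
\Psi:\RR^j\times\RR^{n-j}\to Y,\qquad \Psi(u,y)=(u,|y|\,\theta(y/|y|)),\quad\Psi(u,0)=(u,0).
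\end{equation}
It preserves norms and commutes with dilations and with translations along $\RR^j$. It need not be Lipschitz.

\subsection{The easy implications}\label{sec:easy}

Suppose that $\RR^j\times C$ is a subanalytic homology $n$-manifold. Then the link of $C$ is a homology manifold with the homology of $\SSS^{n-j-1}$. It is a sphere if $\dim C\leq3$. If $\dim C\geq4$ it is a homotopy sphere provided that it is simply connected. With Proposition~\ref{prop:LLC} and Lemma~\ref{lem:hm}, this proves $(4)\Rightarrow(3)$ in Theorem~\ref{theo:main}.

The Arzel\`a--Ascoli theorem gives $(1)\Rightarrow(2)$. For $(2)\Rightarrow(3)$ it remains to check simple connectivity when $j\leq n-4$, and we argue as in \cite{SS}. A bi-Lipschitz homeomorphism $\RR^j\times C\to\RR^n$ sends $\RR^j\times\{0\}$ to a closed set $A$ of Hausdorff dimension $j$. Almost every translate of a piecewise linear $2$-disc misses $A$. So $\RR^n\setminus A\simeq C\setminus\{0\}$ is simply connected.

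Finally, (1) implies (3), and (1) and (3) together imply (4).

\section{Extension of bi-Lipschitz charts}

\subsection{Results from geometric topology}

We use three known results.

\begin{enumerate}
\item[(A)] \emph{Approximation of controlled equivalences} (\cite{CF} for $n\geq5$; \cite{J1} for $n=2$; \cite{J2} and Perelman's theorem for $n=3$; elementary for $n=1$). Let $P$ be a metric topological $n$-manifold, $n\neq4$, let $W\Subset W'\Subset P$ be open, and let $\epsilon>0$. There is $\delta>0$ such that, if a proper map $f:M\to P$ from an $n$-manifold is a $\delta$-equivalence over $W'$, then there is an embedding $\tau:W\to M$ with $f\tau$ within $\epsilon$ of the inclusion.

Here a $\delta$-equivalence over $W'$ is a map with a homotopy inverse defined over $W'$ such that the tracks of both homotopies, measured in $P$, have diameter less than $\delta$. This is the local form of the $\alpha$-approximation theorem, given by its handle induction carried out over a neighbourhood of $\overline W$.

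\item[(B)] \emph{Extension of small embeddings} (\cite{EK}; for the bi-Lipschitz part \cite{Su}, in the quantitative form of \cite[\S3]{TV} and \cite{Lu}). Let $K\subset U\subset\RR^n$ with $K$ compact and $U$ open, and let $g_i:U\to\RR^n$ be embeddings converging uniformly to the inclusion. For large $i$ there are homeomorphisms $G_i$ of $\RR^n$, supported in a fixed compact subset of $U$ and equal to $g_i$ on $K$, that converge uniformly to the identity. If the $g_i$ are uniformly bi-Lipschitz, the $G_i$ can be taken so. This holds for all $n$.

\item[(C)] \emph{Lipschitz approximation} (\cite{Su}, \cite[\S4]{TV}). Let $n\neq4$. A homeomorphism of Lipschitz $n$-manifolds that is locally bi-Lipschitz near a closed set $K$ is a uniform limit of locally bi-Lipschitz homeomorphisms that agree with it on $K$.
\end{enumerate}

\begin{remark}\label{rem:cover}
Suppose that $M$ and $M_i$ are $n$-manifolds in an open set $O\subset\RR^N$, with the $M_i$ uniformly LLC there. Let $\tau_i:W\to M_i$ be embeddings of an open subset of $M\cap O$ that converge uniformly to the inclusion. If points $x_i\in M_i$ approach a compact subset of $W$, then $x_i\in\tau_i(W)$ for large $i$. Indeed, $x_i$ is joined to a point of the image by a path in $M_i$ whose diameter tends to zero. The image meets this path in a closed set, which is open by invariance of domain.
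\end{remark}

\subsection{Stability}

Let $M_i\to M$, and suppose that each $M_i$ is $L$-Euclidean at $(x,1)$ for all its points $x$ in an open set $O$. Then $M\cap O$ is a Lipschitz manifold, by Arzel\`a--Ascoli. A sequence of maps $\sigma_i:W\to M_i$, defined for large $i$ on an open subset of $M\cap O$, is \emph{admissible} if it is uniformly bi-Lipschitz and converges uniformly to the inclusion. Below, ``near $K$'' means on a neighbourhood of $K$ independent of $i$.

\begin{lema}\label{lem:stab}
Let $K\subset K'\subset M\cap O$ be compact, with $K$ possibly empty. Every admissible sequence defined near $K$ agrees near $K$ with an admissible sequence defined near $K'$. This holds for all $n$.
\end{lema}

\begin{proof}
Let $x\in M\cap O$, and take charts $\varphi_i$ of $M_i$ centred at points $x_i\to x$. Their limit points form a compact set of charts of $M$ at $x$. Choose $\tilde\varphi_i$ in this set with $\varphi_i-\tilde\varphi_i\to0$. Then $\tau_i=\varphi_i\tilde\varphi_i^{-1}$ is admissible on a coordinate neighbourhood $W_x$ of $x$.

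By induction over a finite cover we may assume that $K'=K\cup K''$ with $K''\subset W_x$ compact. Let $\sigma_i$ be the given sequence. By Remark~\ref{rem:cover} the maps $\tau_i^{-1}\sigma_i$ are defined near $K\cap K''$. They are uniformly bi-Lipschitz and tend to the inclusion. By (B) they agree near $K\cap K''$ with uniformly bi-Lipschitz homeomorphisms $G_i$ of $W_x$ that tend to the identity.

Use $\sigma_i$ near $K$ and $\tau_iG_i$ near $K''$. On small enough neighbourhoods the two definitions agree. After shrinking the domain, the bi-Lipschitz inequalities hold for pairs closer than a fixed Lebesgue number. For the other pairs they follow from convergence to the inclusion.
\end{proof}

\subsection{The extension lemma}

For the rest of this section let $n\neq4$, and fix $\lambda\geq1$, a subanalytic cone $Y=\RR^j\times C\subset\RR^j\times\RR^{N-j}$, and a homeomorphism $\Psi$ as in (\ref{eq:Psi}). In the next two statements it is essential that $\delta$ is chosen before $L$.

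\begin{lema}\label{lem:ext}
Let $K\subset K'\subset\RR^n$ be compact, let $U\supset K$ be open, let $O\supset\Psi(K')$ be a bounded open subset of $\RR^N$, and let $\epsilon>0$. There is $\delta>0$ such that for every $L$ there is $L'$ with the following property.

Let $M$ be $\delta$-close to $Y$ in $O$, and both $\lambda$-LLC and $L$-Euclidean at $(x,1)$ for all $x\in M\cap O$. Let $h:U\to M$ be $L$-bi-Lipschitz with $|h-\Psi|\leq\delta$. Then $h|_K$ extends to an $L'$-bi-Lipschitz embedding $h':K'\to M$ with $|h'-\Psi|\leq\epsilon$.
\end{lema}

\begin{proof}
Choose a bounded open set $W\supset K'$ with $\Psi(\overline W)\subset O$. Shrinking $U$ and $\epsilon$, we may assume that $U\subset W$ and that $O$ contains the closed $2\epsilon$-neighbourhood of $\Psi(\overline W)$. Let $K_1\subset U$ be a compact neighbourhood of $K$.

\emph{Step 1: the choice of $\delta$.} We claim that some $\delta<\epsilon/2$ has the following property. Suppose that $M\cap O$ is a topological $n$-manifold, $\lambda$-LLC as above and $\delta$-close to $Y$ in $O$, and that $h:U\to M$ is any embedding with $|h-\Psi|\leq\delta$. Then $h|_{K_1}$ extends to an embedding $H:\overline W\to M$ with $|H-\Psi|<\epsilon/2$.

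Suppose that $(M_i,h_i)$ are counterexamples with $\delta_i\to0$. Take an open set $P\Subset Y\cap O$ containing $\Psi(\overline W)$, and a neighbourhood retraction $f$ onto $Y$. For a small fixed $c>0$ and large $i$, the restriction
$$f:\{x\in M_i: f(x)\in P,\ |f(x)-x|<c\}\to P$$
is proper. The maps $\pi_i$ of Lemma~\ref{lem:retr} are homotopy inverses over any $W'\Subset P$. The homotopies are obtained by retracting segments, and the diameters of their tracks tend to zero. By (A) there are embeddings $\tau_i$ into $M_i$ of a neighbourhood of $\Psi(\overline W)$ in $Y$ that converge to the inclusion.

By Remark~\ref{rem:cover} the embeddings $\Psi^{-1}\tau_i^{-1}h_i$ are defined near $K_1$, and they tend to the inclusion. Extend them from $K_1$ to homeomorphisms $G_i$ by (B). Then $H=\tau_i\Psi G_i$ works for large $i$, which proves the claim.

\emph{Step 2: the choice of $L'$.} Fix this $\delta$ and some $L$. Suppose that $(M_i,h_i)$ satisfies the hypotheses and admits no extension with $L'=i$. After passing to a subsequence, $M_i\to M$ and $h_i\to h$. The sequence $h_ih^{-1}$ is admissible near $h(K_1)$. Let $P'$ be the set of points of $M$ at distance at most $\epsilon$ from $\Psi(\overline W)$. Lemma~\ref{lem:stab} gives an admissible sequence $\sigma_i$ near $P'$ with $\sigma_ih=h_i$ on $K_1$.

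Let $H_i$ be given by Step 1. For one large $i$, Remark~\ref{rem:cover} shows that $H=\sigma_i^{-1}H_i:W\to M$ is defined. It is an open embedding, it equals $h$ on $K_1$, and $|H-\Psi|<2\epsilon/3$. By (C) there is a locally bi-Lipschitz embedding $H':W\to M$ with $H'=h$ on $K$ and $|H'-\Psi|<3\epsilon/4$. It is bi-Lipschitz on $K'$.

For all large $l$, the maps $\sigma_lH'$ extend $h_l|_K$, are within $\epsilon$ of $\Psi$, and are uniformly bi-Lipschitz on $K'$. This is a contradiction.
\end{proof}

\subsection{Gluing over infinitely many scales}

We apply Lemma~\ref{lem:ext} to Whitney cubes divided into boundedly many families, a device used in quasiconformal extension by Carleson and by Tukia and V\"ais\"al\"a. We write $x=(x',x'')\in\RR^j\times\RR^{N-j}$.

\begin{prop}\label{prop:glue}
There is $\delta>0$, depending only on $Y$, $\Psi$ and $\lambda$, such that for every $L$ there is $L'$ with the following property. Let $d:\RR^j\to[0,\infty)$ be $1$-Lipschitz with $d(0)\leq1$, and put $w(x)=\max(d(x'),|x''|)$. Let $M$ be a closed set such that
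\begin{enumerate}[(a)]
\item $M$ is $\lambda$-LLC at $(x,100)$ for all $x\in M\cap B_{100}$;
\item $M$ and $Y$ are $\delta s$-close in $B((u,0),s)$ whenever $|u|\leq10$, $0<s\leq100$ and $s\geq2d(u)$;
\item $M$ is $L$-Euclidean at $(x,w(x))$ for all $x\in M\cap B_{100}$ with $w(x)>0$.
\end{enumerate}
Then $M$ is $L'$-Euclidean at $(x,1)$ for all $x\in M\cap B_{1/4}$.
\end{prop}

\begin{proof}
Let $\Delta$ be the closed unit ball of $\RR^n$. It suffices to construct an embedding $h:\Delta\to M$, bi-Lipschitz with a constant independent of $M$ and $d$, such that $|h-\Psi|\leq1/100$ and $h(\Delta)\supset M\cap B_{1/2}$.

\emph{Step 1: the cubes.} For $p=(u,y)\in\RR^n$ put $w(p)=w(\Psi(p))=\max(d(u),|y|)$. This function is $1$-Lipschitz. Consider the maximal closed dyadic cubes $Q$ with $100\diam Q\leq\min_Qw$, and keep those that meet $\Delta$. They cover $\Delta\cap\{w>0\}$, and maximality gives
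$$99\diam Q\leq w\leq203\diam Q\quad\text{on the concentric cube }3Q.$$
So we can colour them with $m=m(n)$ colours in such a way that cubes of one colour have disjoint triples $3Q$.

Call a pair $p,q$ \emph{near} if $|p-q|\leq c\max(w(p),w(q))$, and \emph{far} otherwise. Here $c=c(n)<1$ is so small that, for a near pair, $p\in\frac32Q$ implies $q\in2Q$. There is $\kappa>0$ such that all far pairs satisfy
$$\kappa|p-q|\leq|\Psi(p)-\Psi(q)|\leq\kappa^{-1}|p-q|.$$
Indeed, by the symmetries of $\Psi$ we may assume that $|p-q|=1$ and $p\in\{0\}\times\RR^{n-j}$. Then $|p|\leq1/c$, and we conclude by compactness. Fix $\epsilon_*\leq\min(\kappa c/4,\,1/(1000\lambda))$. Any map $h$ with $|h-\Psi|\leq\epsilon_*w$ satisfies bi-Lipschitz inequalities with a fixed constant on far pairs.

\emph{Step 2: induction on colours.} Let $A_k$ be the union of the cubes $(1+2^{-k})Q$ of colour at most $k$, so $A_0=\emptyset$. We construct $L_k$-bi-Lipschitz maps $h_k:A_k\to M$ with $|h_k-\Psi|\leq\epsilon_kw$.

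For a cube $Q$ of colour $k+1$ put
$$K'=2Q,\qquad U=\mathrm{int}(A_k\cap3Q),\qquad K=2Q\cap\bigcup_{\mathrm{colour}(Q')\leq k}(1+2^{-k-1})Q'.$$
Dilate so that $Q$ has side $1$, and translate along $\ZZ^j$ so that it meets $\{0\}\times\RR^{n-j}$. These operations preserve $Y$ and $\Psi$. After them $Q$ lies in a bounded region, and only finitely many triples $(K,K',U)$ can occur, whatever $d$ is. Let $O$ be the $1$-neighbourhood of $\Psi(K')$. In these coordinates $w\geq1$ on $O$. So (a), (c), and (b) with $s=4w(p)$ for $p\in K'$, give the hypotheses on $M$ in Lemma~\ref{lem:ext}, with $\delta$ multiplied by a constant depending on $n$.

Applying that lemma to the finitely many triples, choose successively $\epsilon_m=\epsilon_*\geq\epsilon_{m-1}\geq\dots\geq\epsilon_0$ and then $\delta\leq\epsilon_*$, so that an error $\epsilon_kw$ on $U$ allows an extension with error $\epsilon_{k+1}w$ on $K'$. These choices do not involve $L$.

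Given $h_k$, we now obtain uniformly bi-Lipschitz extensions $h_Q:2Q\to M$ for all $Q$ of colour $k+1$. Define $h_{k+1}$ as $h_Q$ on $A_{k+1}\cap2Q$, and as $h_k$ elsewhere on $A_{k+1}$. On any near pair, $h_{k+1}$ agrees with $h_k$ or with a single $h_Q$. Far pairs were treated in Step 1. This completes the induction.

\emph{Step 3: conclusion.} If $p\in\Delta$ and $w(p)=0$, then $\Psi(p)\in M$ by (b). Put $h=\Psi$ at these points and $h=h_m$ on the rest of $\Delta$. A pair of distinct points containing a zero of $w$ is far. So $h$ is bi-Lipschitz with a uniform constant, and $|h-\Psi|\leq\epsilon_*w$.

Let $x\in M\cap B_{1/2}$. If $w(x)=0$, then $x=h(x',0)$. Otherwise (b) gives $p\in\Delta$ with $|\Psi(p)-x|\leq4\delta w(x)$, and hence $|h(p)-x|\leq6\epsilon_*w(x)$. By (a), a path in $M\cap B(x,w(x)/100)$ joins $h(p)$ to $x$. This path misses $h(\partial\Delta)$, and $M$ is a manifold along it by (c). By invariance of domain, $h(\Delta)$ meets the path in an open and closed set. So $x\in h(\Delta)$.
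\end{proof}

\section{The recognition theorem}\label{sec:recog}

\subsection{Variation across scales}

For $x\in M$ let $V(M,x,r)$ be the length, in the metric (\ref{eq:D}), of the curve $s\mapsto(M-x)/s$ for $0<s\leq r$.

\begin{lema}\label{lem:V}
The function $V(M,x,r)$ is bounded as $M$ ranges over a subanalytic family.
\end{lema}

\begin{proof}
The functions $s\mapsto\dist(z,(M-x)/s)$ form a subanalytic family. By o-minimality they are monotone on each of at most $m$ intervals, with $m$ independent of $M,x,z$. They take values in $[0,|z|]$. Hence $V\leq m\int|z|e^{-|z|}dz$.
\end{proof}

\subsection{Uniform charts}

\begin{theo}\label{theo:uniform}
Let $(X_i)$ be a homotopically $n$-Euclidean tame sequence, with $n\neq4$, and let $a<1$. There is $L$ such that, for large $i$, the set $X_i$ is $L$-Euclidean at $(x,1)$ for all $x\in X_i\cap B_a$.
\end{theo}

Applied to $(iX)$, this proves Theorem~\ref{theo:main} for $n\neq4$. The stopping time and the Lipschitz graph in the proof are modelled on the corona construction of David and Semmes \cite{DS}.

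\begin{proof}
Fix $a<a'<1$, and let $\lambda$ be given by Proposition~\ref{prop:LLC} for $B_{a'}$. We consider triples $(i,x,r)$ with $x\in X_i$ and $B(x,r)\subset B_{a'}$, and put
$$v(i,x,r)=\sup\{V(X_i,y,r):y\in X_i\cap B(x,r)\}.$$

\emph{Step 1: a counterexample of least variation.} Call a sequence of triples $(i_k,x_k,r_k)$ with $i_k\to\infty$ \emph{bad} if, for some $L_k\to\infty$, the set $X_{i_k}$ is not $L_k$-Euclidean at $(x_k,r_k)$. If the theorem fails, bad sequences exist. Let $v_*$ be the infimum of $\limsup_k v(i_k,x_k,r_k)$ over all of them. It is finite by Lemma~\ref{lem:V}, and it is attained by a diagonal argument. Its definition implies:
\begin{itemize}
\item[$(\dagger)$] for each $\eta>0$ there is $L_\eta$ such that, for large $i$, the set $X_i$ is $L_\eta$-Euclidean at $(x,r)$ whenever $v(i,x,r)\leq v_*-\eta$.
\end{itemize}

Take a bad sequence attaining $v_*$. Multiplying the radii by factors that tend to zero slowly enough keeps it bad and does not increase $v$. Doing so and passing to a subsequence, we make the rescaled sets converge to a weak tangent. Doing so again, we replace this weak tangent by its tangent cone at $0$. Thus we may assume that
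$$Z_k=(X_{i_k}-x_k)/r_k\to Y,\qquad V(Z_k,y,1)\leq v_*+o(1)\ \text{ for }y\in Z_k\cap B_1,$$
where $Y$ is a weak tangent and a cone. The translations preserving $Y$ form a linear subspace, which we take to be $\RR^j\times\{0\}$. So $Y=\RR^j\times C$, and Lemma~\ref{lem:Psi} provides $\Psi$.

Let $\delta<1$ be given by Proposition~\ref{prop:glue} for $Y$, $\Psi$ and $4\lambda$. Put $\tau=\delta/(20\sqrt N)$. By compactness and the choice of $\RR^j$, there is $\gamma\in(0,\delta/10)$ such that, for $|\xi|\leq1$,
\begin{equation}\label{eq:axis}
\max_{|z|\leq\gamma^{-1}-1}|\dist(z+\xi,Y)-\dist(z,Y)|\leq2\gamma\quad\Longrightarrow\quad|\xi''|\leq\tau .
\end{equation}
Put $\beta=\gamma/10$ and $t=\beta/1000$. From now on $Z=Z_k$ with $k$ large. No constant below depends on $k$.

\emph{Step 2: the stopping time.} For $x\in Z$ and $s>0$ let
$$e(x,s)=\max_{|z|\leq1/\gamma}|\dist(z,(Z-x)/s)-\dist(z,Y)|.$$
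This is continuous, and $|e(x,s)-e(y,s)|\leq|x-y|/s$. Since $Z_k\to Y$ and $Y$ is a cone, we may assume that $e(0,s)\leq\beta$ for $t\leq s\leq1$. For $x\in Z\cap B_\beta$ we have $e(x,1)\leq2\beta$, and we define
$$\rho(x)=\inf\{r>0:e(x,s)\leq\gamma\ \text{ for all }s\in[r,1]\}.$$
In particular $\rho(0)\leq t$.

Suppose that $\rho=\rho(x)>0$. Then $e(x,\rho)=10\beta$. So every $y\in Z\cap B(x,\beta\rho)$ satisfies $e(y,1)\leq3\beta$ and $e(y,\rho)\geq9\beta$. The distance functions of $Z-y$ and $(Z-y)/\rho$ therefore differ by at least $6\beta$ at some point of $\bar B_{1/\gamma}$. They are $1$-Lipschitz, so the $D$-distance between the two sets is at least $2\eta$, for some $\eta=\eta(\gamma,N)>0$. Hence
$$V(Z,y,\beta\rho)\leq V(Z,y,1)-2\eta\leq v_*-\eta .$$
By $(\dagger)$, with $L=L_\eta/\beta$,
\begin{equation}\label{eq:charts}
Z\text{ is $L$-Euclidean at }(x,\rho(x))\text{ for all }x\in Z\cap B_\beta\text{ with }\rho(x)>0 .
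\end{equation}

\emph{Step 3: straightening the axis.} For distinct $x,y\in Z\cap B_\beta$ let $s=\max(\rho(x),\rho(y),|x-y|)$. Both $e(x,s)$ and $e(y,s)$ are at most $\gamma$. So (\ref{eq:axis}) applies to $\xi=(y-x)/s$, and gives
\begin{equation}\label{eq:graph}
|x''-y''|\leq2\tau\,(\rho(x)+\rho(y)+|x'-y'|).
\end{equation}
For $u\in\RR^j$ define, with infima over $x\in Z\cap B_\beta$,
$$d(u)=\inf_x\big(\rho(x)+|x'-u|\big),\qquad F_l(u)=\inf_x\big(x''_l+2\tau(\rho(x)+|x'-u|)\big),$$
where $l$ runs over the coordinates of $\RR^{N-j}$. The function $d$ is $1$-Lipschitz and $d(0)\leq t$. The map $F=(F_l)$ is $(\delta/10)$-Lipschitz. The definition bounds $F_l(u)-x''_l$ from above and (\ref{eq:graph}) bounds it from below, so
\begin{equation}\label{eq:F}
|F(u)-x''|\leq\tfrac{\delta}{10}\big(\rho(x)+|x'-u|\big)\qquad\text{for all }u\in\RR^j,\ x\in Z\cap B_\beta .
\end{equation}
The shear $S(x)=(x',x''-F(x'))$ is a $2$-bi-Lipschitz homeomorphism of $\RR^N$, and $|S(0)|\leq t/10$.

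\emph{Step 4: gluing.} We check the hypotheses of Proposition~\ref{prop:glue} for $M=S(Z)/t$ and the function $u\mapsto d(tu)/t$, computing before division by $t$. The points of $S(Z)\cap B_{100t}$ come from $Z\cap B_\beta$. Condition (a) holds with constant $4\lambda$.

For $x\in Z\cap B_\beta$ we have $d(x')\leq\rho(x)$, and $|x''-F(x')|\leq\rho(x)$ by (\ref{eq:F}). So $w(S(x))\leq\rho(x)$, and (\ref{eq:charts}) gives (c) with constant $2L$.

For (b), let $0<s\leq100t$ with $s\geq2d(u)$. Choose $x$ with $\rho(x)+|x'-u|\leq s$. Then $e(x,s)\leq\gamma$, so $Z-(0,x'')$ and $Y$ are $\gamma s$-close in $B((x',0),s/\gamma)$. By (\ref{eq:F}), at the points $z$ with $|z'-u|\leq2s$ the shear differs from the translation by $-(0,x'')$ by at most $3\delta s/10$. Hence $S(Z)$ and $Y$ are $\delta s$-close in $B((u,0),s)$.

By Proposition~\ref{prop:glue}, $M$ is $L'$-Euclidean at $(S(0)/t,1)$. So $Z_k$ is $L''$-Euclidean at $(0,1)$ with $L''$ independent of $k$. This contradicts the badness of the sequence.
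\end{proof}

\subsection{Cones and dimension four}

Result (C) is false in dimension four. We avoid it because, away from its vertex, a subanalytic germ has an interval as a local factor, with uniform constants.

\begin{lema}\label{lem:product}
Let $x_i\to0$ in $X\setminus\{0\}$ and put $X_i=(X-x_i)/|x_i|$. After passing to a subsequence, there are a tame sequence $(Z_i)$ with $0\in Z_i$ and uniformly bi-Lipschitz embeddings
$$\Phi_i:(Z_i\cap B_1)\times(-1,1)\to X_i$$
such that $\Phi_i(0,0)\to0$ and the images contain $X_i\cap B_{c}$ for a fixed $c>0$.
\end{lema}

\begin{proof}
Take a Lipschitz stratification of $X$ with skeleta $X^0\subset X^1\subset\cdots$ and $0\in X^0$ \cite{Pa}. It has the following extension property. If $X^{l-1}\subset W\subset X^l$, a Lipschitz vector field on $W$ that is tangent to the strata and vanishes at $0$ extends to such a field on $X$, with the Lipschitz constant multiplied by at most a fixed number.

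Pass to a subsequence along which each ratio $\dist(x_i,X^l)/|x_i|$ converges, and let $l\geq1$ be the least index for which the limit is zero. Choose $y_i\in X^l$ with $|y_i-x_i|=o(|x_i|)$, and a unit vector $e_i$ tangent to the stratum at $y_i$. The fields equal to $|x_i|e_i$ at $y_i$ and to $0$ on $X^{l-1}$ are uniformly Lipschitz. Extend them to $X$, and then to $\RR^N$. Their flows preserve $X$.

After rescaling we have uniformly Lipschitz fields whose flows preserve $X_i$ and which equal $e_i$ at $p_i=(y_i-x_i)/|x_i|$. They are close to $e_i$ on a ball of small fixed radius about $p_i$. Let $H_i=p_i+e_i^\perp$. For a small fixed $c'$, the flow from $H_i\cap B(p_i,c')$ for times in $(-c',c')$ is a uniformly bi-Lipschitz open embedding into $\RR^N$. Take $Z_i=((X_i\cap H_i)-p_i)/c'$.
\end{proof}

By Arzel\`a--Ascoli, if $Z$ is a weak tangent of $(Z_i)$, then $Z\times\RR$ is homeomorphic to a weak tangent of $X$ off the vertex. Every weak tangent off the vertex is homeomorphic to such a product, for a suitable sequence $(x_i)$.

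\begin{prop}\label{prop:cone}
Let $n$ be arbitrary, and suppose that the weak tangents of $(X,0)$ off the vertex satisfy (i) and (ii) of Definition~\ref{def:HE}. Let $T$ be the tangent cone of $X$. There is a bi-Lipschitz homeomorphism $h:(T,0)\to(X,0)$ with $|h(z)-z|=o(|z|)$.
\end{prop}

\begin{proof}
We first show that for some $L$ the set $X$ is $L$-Euclidean at $(x,|x|)$ for all small $x\neq0$. It suffices to prove this along a subsequence of any sequence $x_i\to0$. The tame sequence $X_i=(X-x_i)/|x_i|$ is homotopically $n$-Euclidean, so Theorem~\ref{theo:uniform} applies if $n\neq4$.

If $n=4$, take $(Z_i)$ as in Lemma~\ref{lem:product}. By Lemma~\ref{lem:hm} its weak tangents are contractible homology $3$-manifolds. By Section~\ref{sec:easy}, $(Z_i)$ is homotopically $3$-Euclidean. Theorem~\ref{theo:uniform} gives uniform charts for $Z_i$, and $\Phi_i$ turns them into uniform charts for $X_i$.

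Now let $M_i=10^iX\to T$ and $A=T\cap\{1\leq|z|\leq2\}$. Lemma~\ref{lem:stab} gives an admissible sequence $\sigma_i$ near $A$. The maps $z\mapsto10\,\sigma_{i-1}(z/10)$ are admissible near $10A$. By the same lemma these two sequences have a common admissible extension $\hat\sigma_i$ near $T\cap\{1\leq|z|\leq20\}$.

The maps $z\mapsto10^{-i}\hat\sigma_i(10^iz)$ agree on the overlaps of the corresponding shells. They define a map $h$ with $|h(z)-z|=o(|z|)$ that is uniformly bi-Lipschitz on each shell. Two points that are not in a common shell have norms differing by a factor at least $2$. So $h$ is bi-Lipschitz near $0$. It is onto a neighbourhood of $0$ by Remark~\ref{rem:cover}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{theo:main}]
Assume (3) with $n=4$, and let $\Sigma$ be the link of $T$. If $Z$ is a weak tangent of $\Sigma$ at a point, then $\RR\times Z$ is a weak tangent of $X$. So $\Sigma$ is homotopically $3$-Euclidean at each point, and hence is a Lipschitz $3$-manifold. It is homeomorphic to $\SSS^3$ by Lemma~\ref{lem:Psi}, and bi-Lipschitz homeomorphic to it by (C). Thus $T$ is bi-Lipschitz to $\RR^4$, and Proposition~\ref{prop:cone} gives (1).
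\end{proof}

\subsection{Consequences}

\begin{theo}\label{theo:conical}
A closed subanalytic germ $(X,0)$ is bi-Lipschitz homeomorphic to the straight cone over a compact Lipschitz $(n-1)$-manifold if and only if its weak tangents off the vertex satisfy (i) and (ii) of Definition~\ref{def:HE}.
\end{theo}

\begin{proof}
If $X$ is such a cone, these weak tangents are bi-Lipschitz to $\RR^n$, and we argue as in Section~\ref{sec:easy}. Conversely, $X$ is bi-Lipschitz to $T$ by Proposition~\ref{prop:cone}. For each weak tangent $Z$ of the link of $T$, the product $\RR\times Z$ is a weak tangent of $X$ off the vertex. So the link is a Lipschitz manifold by Theorem~\ref{theo:main} (for $n=1$ it is a finite set).
\end{proof}

\begin{cor}\label{cor:four}
A subanalytic germ of topological $n$-manifold with $n\leq4$ is bi-Lipschitz homeomorphic to $(\RR^n,0)$ if and only if it is LLC.
\end{cor}

\begin{proof}
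We check (4) for an LLC germ. Only $n=4$ and $j=0$ need attention, so let a cone $C$ be a weak tangent. If $C=T$, then $C\setminus\{0\}$ is simply connected by Lemma~\ref{lem:link}, because $X$ is a manifold.

Otherwise $C$ is off the vertex, or $C=T-v$ with $v\in T\setminus\{0\}$. In the latter case $C$ is the tangent cone of $T$ at $v$, so it is again off the vertex. By Lemmata~\ref{lem:hm} and~\ref{lem:product}, $C$ is homeomorphic to the product of $\RR$ and a polyhedral homology $3$-manifold. Hence $C$ is a manifold, and $C\setminus\{0\}$ is simply connected.
\end{proof}

The bound is sharp. If $H$ is a non simply connected homology $3$-sphere, the product of $\RR$ and the cone over $H$ is an LLC topological $5$-manifold that violates (4). This is the example of \cite{SS}.

\begin{cor}\label{cor:holder}
Suppose that for every $\alpha<1$ a closed subanalytic germ $(X,0)$ has a homeomorphism to $(\RR^n,0)$ which is $\alpha$-H\"older together with its inverse. Then $(X,0)$ is bi-Lipschitz homeomorphic to $(\RR^n,0)$.
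\end{cor}

\begin{proof}
Let $Y$ be a weak tangent. The Hausdorff distance in $\SSS^N=\RR^N\cup\{\infty\}$ from $(X-x)/r$ to $Y$ is a subanalytic function of $(x,r)$. Curve selection and the \L ojasiewicz inequality give $\eta\in(0,1)$ and points $x_r\to0$ such that $X_r=(X-x_r)/r$ and $Y$ are $r^\eta$-close in $B_{r^{-\eta}}$ for small $r$. They also give $m$ such that the points $z$ with $\dist(z,Y)\leq(2+|z|)^{-m}$ lie in a neighbourhood that retracts onto $Y$.

Fix $\kappa>0$ very small in terms of $\eta$, $m$ and $n$, and take $\alpha$ with $2(1-\alpha)<\kappa$. Rescaling the H\"older chart gives charts $\varphi_r:(X_r,0)\to(\RR^n,0)$. Both $\varphi_r$ and $\varphi_r^{-1}$ are defined on the balls of radius $r^{-\eta}$. For $s\geq r$, they send pairs at distance at most $s$ to pairs at distance at most $r^{-\kappa}s$.

Let $f:\SSS^k\to Y$ be continuous. Triangulate the sphere so that the images of the simplices have diameter at most $r^\eta$. Move the images of the vertices to $X_r$, apply $\varphi_r$, extend linearly, and take the cone with vertex $0$. We get a disc $G$ in $\RR^n$. The disc $\varphi_r^{-1}G$ has size $O(r^{-2\kappa})$, and its boundary is within $O(r^{\eta-2\kappa})$ of $f$. Retracting it to $Y$ shows that $f$ is null-homotopic. So all weak tangents are contractible. By Proposition~\ref{prop:LLC} and Lemma~\ref{lem:retr}, $X$ is LLC and there is a retraction $\pi:\RR^N\to Y$ with $|\pi(z)-z|\leq\Lambda\dist(z,Y)$.

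Now let $Y=\RR^j\times C$ with $j\leq n-4$, and let $f$ be a rectifiable loop missing the axis $\RR^j\times\{0\}$. Using $O(r^{-\eta})$ vertices, we obtain a disc $G$ whose boundary has length $O(r^{-\kappa})$. It is covered by $O(r^{-2\eta})$ balls of radius $r^{\eta-\kappa}$. Let $E$ be the set of points of $X_r\cap B_{r^{-3\kappa}}$ within $2\Lambda r^\eta$ of the axis. Then $\varphi_r(E)$ is covered by $O(r^{-(\eta+3\kappa)j})$ balls of the same radius. So the vectors $v$ for which $G+v$ meets $\varphi_r(E)$ form a set of measure at most $r^{\eta(n-j-2)-O(\kappa)}$. Hence some $v$ with $|v|\leq r^{2\kappa}$ is not among them.

The disc $\pi\varphi_r^{-1}(G+v)$ misses the axis, and its boundary tends to $f$ as $r\to0$. So $C\setminus\{0\}$ has no essential loops. It is connected by Lemma~\ref{lem:hm}, and (4) holds.
\end{proof}

\begin{remark}\label{rem:PL}
The cone over a PL homotopy $4$-sphere satisfies (3). A subanalytic homeomorphism from it to $(\RR^5,0)$ would make the sphere PL standard, by the uniqueness of subanalytic triangulations \cite{SY}. So a version of Theorem~\ref{theo:main} with subanalytic charts would imply the smooth Poincar\'e conjecture in dimension four.
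\end{remark}

\section{The MD fundamental groups of normal surface singularities}

The introduction of \cite{MDpi} asks whether the inner and outer MD fundamental groups of a normal surface singularity detect Lipschitz normal embedding (LNE). It also asks whether the inner ones determine the inner geometry, apart from cyclic quotients. To our knowledge, the homological analogue of the first question was answered negatively for real germs by N.~Nguyen. We give normal complex counterexamples to both questions.

For an ample line bundle $\calL$ on a smooth projective curve $E$, put
$$X_\calL=\mathrm{Spec}\bigoplus_{k\geq0}H^0(E,\calL^k),$$
embedded by homogeneous generators. This surface is normal, and $X_\calL\setminus\{0\}$ is the complement of the zero section in $\calL^{-1}$. Its link depends only on the genus $g$ of $E$ and on $\deg\calL$. For $g>0$ it is not a cyclic quotient.

\begin{theo}\label{theo:LNE}
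There are normal surface singularities $X$ and $X'$ such that $X'$ is LNE, $X$ is not, and there are metric homotopy equivalences
$$X'\to(X,d_{inn})\xrightarrow{\ \mathrm{id}\ }(X,d_{out}).$$
In particular these maps induce isomorphisms of all MD homotopy and homology groups, for every $b$.
\end{theo}

\begin{proof}
Let $E$ be non-hyperelliptic of genus $g\geq3$, and let $p\in E$. Take $X=X_\calL$ with $\calL=K_E(2p)$, and $X'=X_{\calL'}$ with $\calL'$ very ample of degree $2g$. The germ $X'$ is a Lipschitz graph over the cone over a smooth projective curve, so it is LNE. Identify $X'$ with $X$ by a semialgebraic $C^1$ isomorphism of complex line bundles, and let $d'$ be the outer metric of $X'$. Then $d_{out}\leq d_{inn}\lesssim d'$.

The system $|\calL|$ is base point free and injective, it is immersive outside $p$, and its vanishing orders at $p$ begin with $0,2,3$. The bundle $\calL^2$ is very ample. Let $s$ be a coordinate at $p$, valid for $|s|\leq s_0$ with $s_0$ small, and let $\tau$ be a generator of degree one that does not vanish at $p$. A generator of degree $k$ has the form $\tau^k(B(s^2,s^3)+cs)$ with $B$ holomorphic. Here $c=0$ if $k=1$, and $c\neq0$ for some generator with $k=2$. Conversely, $s^2$ and $s^3$ are holomorphic functions of the ratios of generators of degree one. So for two points with $|s_1|,|s_2|\leq s_0$ and $|\tau_1|\geq|\tau_2|$,
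\begin{align*}
d_{out}&\asymp|\tau_1-\tau_2|+|\tau_1|\big(|s_1^2-s_2^2|+|s_1^3-s_2^3|\big)+|\tau_1|^2|s_1-s_2|,\\
d'&\asymp|\tau_1-\tau_2|+|\tau_1||s_1-s_2|.
\end{align*}
For pairs not contained in $\{|s|\leq s_0/2\}$, the generators of degree one already give $d_{out}\asymp d'$.

For $\tau>0$, the points $(\tau,\pm\sqrt\tau)$ are at outer distance $\asymp\tau^{5/2}$. Along any path between them, either the first coordinate or $s^2$ varies by at least $\tau/2$. So their inner distance is $\gtrsim\tau^2$, and $X$ is not LNE.

Let $\chi$ be a semialgebraic Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,s_0/2]$ and to $0$ near $s_0$. For $\sigma\in[0,1]$ put
$$c_\sigma(\tau,s)=\big(\tau,(1-\sigma\chi(|s|))s\big),$$
extended by the identity. By the formulas above, the maps $c_\sigma$ are uniformly Lipschitz for $d'$ and for $d_{out}$, and hence also for $d_{inn}$. They are linearly vertex approaching and fix the fibre over $p$, where we place the base point. Moreover $c_1:(X,d_{out})\to(X,d')$ is Lipschitz. So $c_1$ is a metric homotopy inverse of both maps in the statement. Metric homotopy invariance \cite{MDH,MDpi} gives the last assertion.
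\end{proof}

\begin{theo}\label{theo:inner}
For every $g\geq4$ there are $g-2$ normal surface singularities, none of them a cyclic quotient, which have homeomorphic links and isomorphic systems of inner MD fundamental groups $MD\pi_1^\star$, and no two of which are inner bi-Lipschitz homeomorphic.
\end{theo}

\begin{proof}
Fix $E$ of genus $g$. For $3\leq r\leq g$ choose positive integers $n_1=1,n_2,\dots,n_r$ with sum $g$, and general points $p_1,\dots,p_r$. Let $\calL=\calO(\sum n_ip_i)$ and $X=X_\calL$. Vanishing to order $n_i$ at the general points $p_i$ imposes independent conditions on $|K_E|$, so $h^0(\calL)=1$. As the points vary, $\calL$ moves in a family of dimension $r\geq3$. The bundles of degree $g$ with $\calL^2\otimes K_E^{-1}$ effective form a family of dimension $2$. Hence $\calL^2$ is very ample. Let $z$ be the generator of degree one, and $y$ a basis in degree two.

\emph{The inner geometry determines $r$.} In local coordinates $(\tau,s)$ on $\calL^{-1}$, the maximal ideal pulls back to $\tau\cdot(s^{n_i},\tau)$ at $p_i$, and to $(z)$ along the rest of the zero section. So its normalized blow-up has exactly $r$ exceptional curves, one for each $p_i$. These correspond to the components of the thick part of $X$, whose number is an inner bi-Lipschitz invariant \cite{BNP}.

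\emph{For $b\geq2$, the group $MD\pi^b_1$ is that of the link.} Write points as $t\xi$, where $\xi$ lies in a small coordinate ball about a unit vector of $\calL^{-1}$. Since $y$ is an immersion there, the induced Riemannian metric is uniformly equivalent to
$$t^4\big(|d\xi|^2+t^{-2}|dz(\xi)|^2\big).$$
In suitable coordinates $\xi=(v,s)$ we have $z=\mathrm{const}+s^m$ with $m\geq1$. The expanding substitution $s\mapsto s(1+|s|^{m-1}/t)$ makes the bracket uniformly equivalent to the Euclidean metric. The norm of the point $t\xi$ is $O(t)$. So a normal embedding $\tilde X$ of $(X,d_{inn})$ is uniformly Euclidean at $(x,|x|^2)$ for small $x\neq0$.

By Lemma~\ref{lem:retr}, for $b'>2$ the $b'$-horn neighbourhood of $\tilde X$ retracts to $\tilde X$. The linear homotopy from the inclusion to the retraction stays in the $b''$-horn neighbourhood for every $b''<b'$. By the comparison theorem of \cite[\S5.2]{MDpi}, the group $MD\pi_1^b$ is the direct limit over $b'>b$ of the fundamental groups of the punctured horn neighbourhoods. So $MD\pi_1^\infty\to MD\pi_1^b$ is an isomorphism for $b\geq2$.

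\emph{For $b<2$, the group $MD\pi^b_1$ is trivial.} This is clear for $b<1$. For $b\geq1$ it is a quotient of $\pi_1(X\setminus\{0\})$, by the homotopy model of \cite[\S6]{MDpi}. So it is a quotient of the fundamental group of $\{z\neq0\}\cong\{z=1\}\times\CC^*$. If $\ell$ is a subanalytic loop in $\{z=1\}$, its images $t\cdot\ell$ under the $\CC^*$-action have norm $\asymp t$ and length $O(t^2)$. So $\ell$ is trivial in $MD\pi_1^b$. A meridian of the fibre over $p_1$ is trivial in $X\setminus\{0\}$, and it maps to a generator of $\pi_1(\CC^*)$ because $n_1=1$. Hence $MD\pi_1^b$ is trivial.

Thus the system $MD\pi_1^\star$ does not depend on $r$.
\end{proof}

Two questions are left open.

\begin{problem}
Does Theorem~\ref{theo:main} hold with subanalytic charts in dimension at most four? In higher dimension, does it suffice to add that all the links in Definition~\ref{def:HE} are PL spheres?
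\end{problem}

\begin{problem}
Is every normal complex germ that is homotopically Euclidean for the inner metric smooth? By Theorem~\ref{theo:main}, this is equivalent to a version of Mumford's smoothness theorem for the inner Lipschitz geometry in all dimensions and codimensions.
\end{problem}

\begin{thebibliography}{99}

\bibitem{Be} E. G. Begle, \emph{Regular convergence}, Duke Math. J. 11 (1944).

\bibitem{Bi} L. Birbrair, \emph{Local bi-Lipschitz classification of 2-dimensional semialgebraic sets}, Houston J. Math. 25 (1999).

\bibitem{BFG} L. Birbrair, A. Fernandes, V. Grandjean, \emph{Collapsing topology of isolated singularities}, arXiv:1208.4328.

\bibitem{BFGO} L. Birbrair, A. Fernandes, V. Grandjean, D. O'Shea, \emph{Choking horns in Lipschitz geometry of complex algebraic varieties}, arXiv:1206.3105.

\bibitem{BFLS} L. Birbrair, A. Fernandes, L\^e D. T., J. E. Sampaio, \emph{Lipschitz regular complex algebraic sets are smooth}, Proc. Amer. Math. Soc. 144 (2016).

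\bibitem{BM} L. Birbrair, T. Mostowski, \emph{Normal embeddings of semialgebraic sets}, Michigan Math. J. 47 (2000).

\bibitem{BNP} L. Birbrair, W. D. Neumann, A. Pichon, \emph{The thick-thin decomposition and the bilipschitz classification of normal surface singularities}, Acta Math. 212 (2014).

\bibitem{Ca} J. W. Cannon, \emph{Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. 110 (1979).

\bibitem{CF} T. A. Chapman, S. Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979).

\bibitem{DS} G. David, S. Semmes, \emph{Singular integrals and rectifiable sets in $\RR^n$}, Ast\'erisque 193 (1991).

\bibitem{DT} G. David, T. Toro, \emph{Reifenberg parameterizations for sets with holes}, Mem. Amer. Math. Soc. 215 (2012).

\bibitem{Ed} R. D. Edwards, \emph{The topology of manifolds and cell-like maps}, Proceedings of the ICM (Helsinki, 1978).

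\bibitem{EK} R. D. Edwards, R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem{FS} A. Fernandes, J. E. Sampaio, \emph{On characterization of smoothness of complex analytic sets}, arXiv:2110.08199.

\bibitem{MDpi} J. Fern\'andez de Bobadilla, S. Heinze, M. Pe Pereira, \emph{Moderately Discontinuous Homotopy}, Int. Math. Res. Not. 2022, no. 23; section numbers refer to arXiv:2007.01538.

\bibitem{MDH} J. Fern\'andez de Bobadilla, S. Heinze, M. Pe Pereira, J. E. Sampaio, \emph{Moderately Discontinuous Homology}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{GPW} K. Grove, P. Petersen, J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. 99 (1990).

\bibitem{HK} J. Heinonen, S. Keith, \emph{Flat forms, bi-Lipschitz parametrizations, and smoothability of manifolds}, Publ. Math. IH\'ES 113 (2011).

\bibitem{J1} W. Jakobsche, \emph{Approximating homotopy equivalences of surfaces by homeomorphisms}, Fund. Math. 118 (1983).

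\bibitem{J2} W. Jakobsche, \emph{Approximating homotopy equivalences of 3-manifolds by homeomorphisms}, Fund. Math. 130 (1988).

\bibitem{La} T. J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\RR^n$}, Bull. London Math. Soc. 34 (2002).

\bibitem{LS} J.-M. Lion, P. Speissegger, \emph{A geometric proof of the definability of Hausdorff limits}, Selecta Math. 10 (2004).

\bibitem{Lu} J. Luukkainen, \emph{Respectful deformation of bi-Lipschitz and quasisymmetric embeddings}, Ann. Acad. Sci. Fenn. Ser. A I Math. 13 (1988).

\bibitem{Pa} A. Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).

\bibitem{Sa1} J. E. Sampaio, \emph{Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}, Selecta Math. 22 (2016).

\bibitem{Sa2} J. E. Sampaio, \emph{Log-Lipschitz and H\"older regularity imply smoothness for complex analytic sets}, arXiv:2404.06943.

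\bibitem{Se} S. Semmes, \emph{Good metric spaces without good parameterizations}, Rev. Mat. Iberoamericana 12 (1996).

\bibitem{SY} M. Shiota, M. Yokoi, \emph{Triangulations of subanalytic sets and locally subanalytic manifolds}, Trans. Amer. Math. Soc. 286 (1984).

\bibitem{SS} L. Siebenmann, D. Sullivan, \emph{On complexes that are Lipschitz manifolds}, in Geometric Topology (Athens, Ga., 1977), Academic Press, 1979.

\bibitem{Su} D. Sullivan, \emph{Hyperbolic geometry and homeomorphisms}, in Geometric Topology (Athens, Ga., 1977), Academic Press, 1979.

\bibitem{TV} P. Tukia, J. V\"ais\"al\"a, \emph{Lipschitz and quasiconformal approximation and extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981), 303--342.

\end{thebibliography}

\end{document}
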